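# The giant component of a percolated random graph with arbitrary degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose a simple graph uniformly among those with a given degree sequence, and keep each edge with probability $p$. We determine the order of the largest component up to $o(n)$, show that all other components have order $o(n)$, and give a necessary and sufficient condition for a giant to exist. The degrees and $p$ are arbitrary, apart from two degenerate families in which the order need not be concentrated. The main tool is a coupling, valid for every degree sequence, between the uniform graph and an explicit model that differs from it in a vanishing fraction of edges.

## 1. Introduction

Let $d=(d_v)_{v\in V}$ be the degree sequence of a simple graph on $n$ vertices, with all $d_v\ge1$. Put $d(U)=\sum_{v\in U}d_v$, $m=d(V)$, $\bar d=m/n$ and $\Delta=\max_v d_v$. Let $G$ be uniform on the set $\mathcal G(d)$ of simple graphs with these degrees.

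The graph $G_p$ keeps each edge independently with probability $p\in(0,1]$. Kept edges are called *open*. Let $L_1\ge L_2$ be the orders of the two largest components of $G_p$. Limits are taken along an arbitrary sequence of pairs $(d,p)$ with $n\to\infty$, and *whp* means with probability tending to 1.

### 1.1 Previous results

- The limit of $L_1/n$ is known when the degree distribution converges and is uniformly integrable. This is due to Bollobás and Riordan [BR], extending Molloy and Reed [MR], Fountoulakis [F] and Janson [J].
- For $p=1$, Joos, Perarnau, Rautenbach and Reed [JPRR] determined which degree sequences give a giant. They asked for its precise size, and raised the problem of percolation with arbitrary degrees. Addario-Berry, Reed and Yap [ARY] proved that this giant is unique.
- For $\bar d=O(1)$, Fountoulakis, Joos and Perarnau [FJP] gave conditions for a giant to exist in $G_p$, but did not determine its size.
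- Lichev, Mitsche and Perarnau [LMP] studied the case $\bar d\to\infty$, which was raised in [BR]. Suppose $\delta n+o(n)$ vertices have degree at least $D$. They showed that whp $L_1\le\delta n+o(n)$ if $pD\to0$, and $L_1\ge\delta n-o(n)$ if $pD\to\infty$. They also exhibited multiple jumps of $L_1$, and left the classification open.
- In the cut metric, $G$ is close to the $\beta$-model defined below for dense sequences satisfying a strict Erdős–Gallai condition [CDS], so that [BBCR] determines the giant in that case. Mehrdad [M1] extended the approximation to $\bar d\gg\log n\,\log(2\bar d)$. He also obtained a rank-one limit for integrable degree profiles with $1\ll\bar d\ll n$ [M2].

### 1.2 Two models

**The $\beta$-model.** Let $W$ maximise
$$\sum_{u<v}\bigl(-W_{uv}\log W_{uv}-(1-W_{uv})\log(1-W_{uv})\bigr)$$
over symmetric matrices with entries in $[0,1]$, zero diagonal and row sums $d$. Let $\Phi$ be the maximum. The random graph $\Gamma$ has independent edges with probabilities $W_{uv}$.

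**The hybrid model.** Let $H=\{v:d_v>m^{2/5}\}$ and $L=V\setminus H$. Given positive weights $x=(x_h)_{h\in H}$ and $y$, form a random graph $F$ by the following independent choices.

- Join each pair $h,h'\in H$ with probability $x_hx_{h'}/(1+x_hx_{h'})$.
- Join each $v\in L$ to a set $S_v\subseteq H$ of size at most $d_v$, where
$$\mathbb P(S_v=S)\ \propto\ \frac{y^{d_v-|S|}}{(d_v-|S|)!}\prod_{h\in S}x_h .$$

Put $k_v=d_v-|S_v|$, $s=\sum_{v\in L}k_v$ and $\sigma=\mathbb Es$. We require
$$\mathbb E\deg_F h=d_h\quad(h\in H),\qquad y^2=1+\sigma. \tag{1}$$
Section 3.1 shows that (1) always has a solution, provided we allow limits of these laws as $x$ varies with $y$ fixed. Fix any solution.

Give each $v\in L$ exactly $k_v$ half-edges and pair them uniformly, discarding a uniformly chosen one if $s$ is odd. Adding the resulting edges to $F$ gives the multigraph $M$.

### 1.3 Results

The *distance* between two multigraphs on $V$ is the number of edge insertions and deletions needed to pass from one to the other.

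**Theorem 1.** There is an absolute constant $C$ such that, for every $d$ and every 1-Lipschitz function $f$ on multigraphs,
$$\mathbb E|f(G)-\mathbb Ef(M)|\le Cm^{19/20}\log m,$$
$$\mathbb E|f(G)-\mathbb Ef(\Gamma)|\le Cm^{19/20}\log m+Cm\sqrt{\log(2\bar d)/\bar d}.$$
Moreover, $G$ can be coupled with $M$, and with $\Gamma$, so that the expected distance is at most the corresponding bound.

Call a sequence of pairs $(d,p)$ *exceptional* if one of the following holds along a subsequence.

- **(E1)** $\bar d=O(1)$, all but $o(n)$ degrees equal 1, and $p(1-p)\Delta=\Omega(n)$.
- **(E2)** $\sum_v|d_v-2|=o(n)$ and $p\to1$.

In both families $L_1/n$ can fail to concentrate. Examples are $d=(n/4,n/4,1,\dots,1)$ with $p=1/2$ [FJP], and 2-regular graphs with $p=1$ [JPRR].

Write
$$\lambda=p\bar d,\qquad N=\sum_v\bigl(1-(1-p)^{d_v}\bigr).$$
Thus $N$ is the expected number of non-isolated vertices. Every sequence has a subsequence in one of the three regimes below.

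**Theorem 2 (size and uniqueness).**

**(a)** If $\lambda\to\infty$, then $L_1=(1+o_{\mathbb P}(1))N$ and $L_2=o_{\mathbb P}(N)$.

**(b)** If $\lambda=O(1)$ and $\bar d\to\infty$, then $L_1=\sum_v\rho_v+o_{\mathbb P}(n)$ and $L_2=o_{\mathbb P}(n)$. Here $\rho$ is the largest solution in $[0,1]^V$ of
$$\rho_v=1-\exp\Bigl(-p\sum_uW_{uv}\rho_u\Bigr).$$

**(c)** If $\bar d=O(1)$ and the sequence is not exceptional, then $L_1=n-g(\xi)+o_{\mathbb P}(n)$ and $L_2=o_{\mathbb P}(n)$. Here
$$g(z)=\sum_{v\in L}\mathbb E\bigl[(1-p)^{|S_v|}z^{k_v}\bigr],$$
and $\xi$ is the smallest root in $[0,1]$ of $\xi=1-p+p\,g'(\xi)/\sigma$. If $\sigma=0$, take $\xi=1$.

Say that *there is a giant* if $L_1\ge cn$ whp for some constant $c>0$.

**Theorem 3 (threshold).** Suppose the sequence is not exceptional.

**(a)** If $\bar d=o(n)$, there is a giant if and only if, for some constant $C>0$ and all large $n$,
$$N\ge \frac nC\qquad\text{and}\qquad\sum_vd_v\min\{p(d_v-1),C\}\ge\Bigl(1+\frac1C\Bigr)m. \tag{2}$$

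**(b)** If $\bar d=\Omega(n)$, there is a giant if and only if $\liminf p\|W\|>1$, where $\|W\|$ is the largest eigenvalue of $W$.

Outside the exceptional families, these theorems answer the size and percolation questions of [JPRR], and give the classification sought in [LMP] at linear scale. Theorem 2(c) is new even for $p=1$. We do not determine the order of sublinear components when $\lambda=O(1)$.

**Example.** The Molloy–Reed formula can give the wrong size. Take $\sqrt n$ vertices of degree $a\sqrt n$, where $0<a<4$, and let all other degrees be 3. Then $|S_v|$ is asymptotically $\mathrm{Bin}(3,t)$, and (1) becomes
$$a=3t+\frac{3t^2}{1-t+3t^2}.$$
For fixed $p\in(0,1)$ we get $L_1/n\to1-\zeta^3$, where $\zeta\in[0,1]$ solves $\zeta=1-p+p(1-t)\zeta^2$. The configuration model would instead give $t=a/(3+a)$.

Sections 2 and 3 prove Theorem 1 by an entropy argument. Sections 4 and 5 use switchings to show that large components merge. Sections 6 and 7 derive the formulas and the threshold.

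## 2. Repairing degrees

Gishboliner [G] proved a repair lemma at the scale $n^2$. We need one at the scale $m$. The proof combines layer counting for augmenting paths, as in [ET], with the rounding idea of [FHM].

**Lemma 4.** If $G'$ is a simple graph on $V$ with $\sum_v|\deg_{G'}v-d_v|=k$, then $G'$ is at distance $O(\sqrt{k(m+k)}\log n)$ from $\mathcal G(d)$.

*Proof.* We first repair the adjacency matrix without keeping it symmetric. Let $A$ be a 0–1 matrix with zero diagonal whose row and column sums differ from $d$ by a total of $2f$, where $1\le f\le k$. Initially $f=k$.

Form a digraph on the rows and columns. For $i\ne j$, direct an arc from row $i$ to column $j$ if $A_{ij}=0$, and the opposite way if $A_{ij}=1$. The *sources* are the deficient rows and overfull columns. The *sinks* are the overfull rows and deficient columns.

Flipping the entries along a source–sink path reduces $f$ by one. The entries where $A$ differs from the adjacency matrix of a member of $\mathcal G(d)$ form a flow of value $f$. So there are $f$ arc-disjoint source–sink paths.

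Let $\ell$ be the length of a shortest source–sink path, and let $V_t$ be the set of nodes at distance $t$ from the sources. For $t<\ell$ there are at least $f$ arcs from $V_t$ to $V_{t+1}$. Hence, if $V_t\cup V_{t+1}$ contains $r_t$ rows and $c_t$ columns, then $r_tc_t\ge f$.

Among the multiples $t$ of 3 in $[0,\ell)$, choose $q\ge\ell/(3\log_2 2n)$ for which the numbers $r_t$ are within a factor 2 of each other. For chosen $t<t'$, no arc goes from $V_t\cup V_{t+1}$ to $V_{t'}\cup V_{t'+1}$. So the rows of the former and the columns of the latter form a block of $r_tc_{t'}\ge f/2$ entries, all equal to 1 except on the diagonal.

These blocks are disjoint, and $A$ has at most $m+2k$ ones. Therefore $\binom q2f/2\le m+2k+n$, which gives $\ell=O(\sqrt{(m+k)/f}\,\log n)$. Summing over $f\le k$, we reach a matrix $A$ with all row and column sums correct after $O(\sqrt{k(m+k)}\log n)$ flips.

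Now put $X=(A+A^{\mathsf T})/2$. The pairs with $X_{uv}=1/2$ form a graph with even degrees. Its number of edges is at most the number of flips, and is even because $m$ is even. In each component with an even number of edges, round alternately up and down along an Euler tour.

Pair off the remaining components. For each pair, take a vertex $u$ in one and $v$ in the other, so that $X_{uv}\in\{0,1\}$. Alternate rounding along Euler tours from $u$ and $v$ changes only the degrees of $u$ and $v$, each by $\pm1$ with a sign we can choose. Choose the signs so that flipping $X_{uv}$ cancels both changes. The result lies in $\mathcal G(d)$ and is within the stated distance. ∎

## 3. Proof of Theorem 1

### 3.1 Maximum entropy

Write $\operatorname{Ent}$ for Shannon entropy. We use a standard fact about exponential families [CS, Chapter 3]. Let $\Omega$ be finite, $w:\Omega\to(0,\infty)$, $T:\Omega\to\mathbb Z^k$ and $t\in T(\Omega)$. Let $Q$ be the unique law maximising $\operatorname{Ent}(Q)+\mathbb E_Q\log w$ subject to $\mathbb E_QT=t$, and let $J$ be the maximum. Then $Q$ is a limit of laws $Q_x\propto wx^T$ with $x\in(0,\infty)^k$.

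Put $Z(x)=\sum_\omega w(\omega)x^{T(\omega)-t}$. The relative entropy of $Q$ with respect to $Q_x$ is $\log Z(x)-J$. Consequently
$$\log Z(x)\ge J,\qquad \log Z(x)\to J\ \text{ as }Q_x\to Q,\qquad Q(\omega)=w(\omega)e^{-J}\ \text{ if }T(\omega)=t. \tag{3}$$

First take $\Omega$ to be all simple graphs, $w=1$, $T$ the degree sequence and $t=d$. Then $Q$ is the law of $\Gamma$ and $J=\Phi$. Thus $W$ is a limit of matrices with off-diagonal entries $x_ux_v/(1+x_ux_v)$, and
$$|\mathcal E|=e^{\Phi}\,\mathbb P(\Gamma\in\mathcal E)\qquad\text{for }\mathcal E\subseteq\mathcal G(d). \tag{4}$$

Next take $\Omega$ to be the set of *skeletons*: simple graphs with no edge inside $L$ and degree at most $d_v$ at each $v\in L$. Let $w=y^s/\prod_vk_v!$, let $T$ list the degrees in $H$, and let $t=(d_h)_{h\in H}$. Then $Q_x$ is the law of $F$ with weights $(x,y)$.

The maximiser $Q$ depends continuously on $y$, since it is the unique maximiser of a jointly continuous function on a fixed compact set. As $0\le\sigma\le m$, the intermediate value theorem gives a solution of (1). From now on $J$ and $Z$ refer to the chosen solution, and we put
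$$\Psi=J-y^2/2 .$$

### 3.2 Concentration in the models

A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. A random subset $S$ of a finite set is *strongly Rayleigh* if $\mathbb E\prod_{i\in S}z_i$ is stable. For such $S$ and any 1-Lipschitz $f$, Pemantle and Peres [PP, Theorem 3.2] proved
$$\mathbb P(|f(S)-\mathbb Ef(S)|>t)\le5\exp\Bigl(-\frac{t^2}{16(t+2\mathbb E|S|)}\Bigr). \tag{5}$$

The elementary symmetric polynomials $e_j$ are stable. Products, positive rescalings of variables, real specialisations and limits of bounded degree preserve stability, unless the result is zero [BBL]. The generating polynomial of $S_v$ is proportional to
$$\lim_{R\to\infty}e_{d_v}\bigl((x_hz_h)_{h\in H},\,y/R,\dots,y/R\bigr),$$
with $R$ copies of $y/R$. So the edge set of $F$ is strongly Rayleigh, as is that of $\Gamma$.

Setting all $z_h$ equal shows that $|S_v|$ has a real-rooted generating function of degree at most $d_v$. It is therefore distributed as a sum of $d_v$ independent Bernoulli variables. Hence $k_v$ and $s$ are also distributed as sums of independent Bernoulli variables.

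We claim that, for 1-Lipschitz $f$ and an absolute constant $c>0$,
$$\mathbb P(|f(M)-\mathbb Ef(M)|>t)\le7e^{-ct^2/(m+t)}, \tag{6}$$
and likewise for $\Gamma$. For $\Gamma$ this follows directly from (5).

For $M$, Azuma's inequality for pairings [W, Theorem 2.19] gives the tail bound $2e^{-ct^2/m}$ for $f(M)-\mathbb E[f(M)\mid F]$. Adding an edge to a skeleton removes at most one half-edge. Couple the two pairings by deleting that half-edge and pairing its former partner with the discarded half-edge, if both exist. This shows that $F\mapsto\mathbb E[f(M)\mid F]$ is $O(1)$-Lipschitz on skeletons, which are closed under edge deletion. Extend this function to all edge sets with the same Lipschitz constant and apply (5). This proves (6).

### 3.3 Counting

**Lemma 5.**

1. For $\mathcal E\subseteq\mathcal G(d)$ we have $|\mathcal E|\le O(\sqrt m)\,e^{\Psi}\,\mathbb P(M\in\mathcal E)^{1/2}$.
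2. $\log|\mathcal G(d)|\ge\Psi-O(m^{9/10}\log^2m)$.
3. $\Phi\le\Psi+n\log(2\bar d+1)+1/2$.

In particular, $\log|\mathcal G(d)|=\Psi+O(m^{9/10}\log^2m)$ for every $d$.

*Proof.* Put $I(j)=j\log(j/y^2)-j+y^2\ge0$, so that
$$(j/e)^{j/2}=y^je^{-y^2/2}e^{I(j)/2}. \tag{7}$$

*Part 1.* For $z\ge0$ we have $\mathbb Ez^s\le e^{\sigma(z-1)}\le e^{1+y^2(z-1)}$. Taking $z=j/y^2$ gives $\mathbb P(s=j)\le e^{1-I(j)}$. Hence $\mathbb Ee^{I(s)}\le e(m+1)$.

Let $G_0\in\mathcal G(d)$. By (3), its skeleton has probability $e^{-J}y^s/\prod k_v!$. Exactly $\prod k_v!$ of the $(s-1)!!\le\sqrt2(s/e)^{s/2}$ pairings then produce $G_0$. By (7),
$$\mathbb P(M=G_0)\ge e^{-\Psi-I(s)/2}/\sqrt2 .$$
So $|\mathcal E|\le\sqrt2\,e^\Psi\,\mathbb E[e^{I(s)/2}\mathbf 1_{M\in\mathcal E}]$. Now apply Cauchy–Schwarz.

*Part 2.* The multigraph $M$ determines $F$. Given $F$, there are at least $(s/e)^{s/2}\ge y^se^{-y^2/2}$ pairings, and each multigraph arises from at most $\prod k_v!$ of them. Hence
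$$\operatorname{Ent}(M)\ge\operatorname{Ent}(F)+\mathbb E\log w(F)-y^2/2=\Psi .$$

The edges at a vertex $h\in H$ are independent, so $\mathbb E|\deg_Fh-d_h|\le\sqrt{d_h}\le d_hm^{-1/5}$. Given $F$, the expected number of loops and pairs of parallel edges is $O(1+\max k_v^2)=O(m^{4/5})$. Deleting loops and surplus parallel edges therefore leaves a simple graph with expected total degree error $O(m^{4/5})$.

By Lemma 4 and Jensen's inequality, $M$ is at expected distance $O(m^{9/10}\log m)$ from $\mathcal G(d)$. Encode $M$ by a nearest member of $\mathcal G(d)$ and a list of edits, at $O(\log n)$ bits each. This gives
$$\operatorname{Ent}(M)\le\log|\mathcal G(d)|+O(m^{9/10}\log^2m).$$

*Part 3.* Work with finite weights $(x_h)$, and write
$$P(t)=e^{yt}\prod_{h\in H}(1+x_ht)=\sum_jc_jt^j .$$
The normalising constant for $S_v$ is $c_{d_v}$. For $v\in L$ define $x_v=c_{d_v-1}/c_{d_v}$. Then
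$$\mathbb Ek_v=yx_v,\qquad\mathbb P(h\in S_v)\le x_hx_v. \tag{8}$$

Since $P$ is a limit of real-rooted polynomials, Newton's inequalities show that $j!\,c_j$ is log-concave. So the terms $c_jx_v^j$ are largest at $j=d_v$, and from $j=2d_v-1$ onwards they decrease by a factor of at least 2 at each step. Thus
$$P(x_v)\le(2d_v+1)c_{d_v}x_v^{d_v}.$$

Put $Y=\sum_{v\in L}x_v$. Apply the first inequality of (3) to the $\beta$-model, using $\log(1+x_ux_v)\le x_ux_v$ for pairs inside $L$:
$$\begin{aligned}\Phi&\le\sum_{u<v}\log(1+x_ux_v)-\sum_vd_v\log x_v\\&\le\log Z(x)+\sum_{v\in L}\log(2d_v+1)-yY+Y^2/2 .\end{aligned}$$
As $Q_x\to Q$, we have $\log Z(x)\to J$ and $Y\to\sigma/y=y-1/y$. The last two terms tend to $-y^2/2+1/(2y^2)$. Since $y\ge1$, Jensen's inequality finishes the proof. ∎

*Proof of Theorem 1.* Parts 1 and 2 of Lemma 5, together with (6), give
$$\mathbb P(|f(G)-\mathbb Ef(M)|>t)\le\exp\Bigl(O(m^{9/10}\log^2m)-\frac{ct^2}{2(m+t)}\Bigr).$$
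Using (4) and parts 2 and 3 gives the same bound for $\Gamma$, with $n\log(2\bar d+1)$ added to the exponent. Integrating over $t$ yields the two inequalities. The couplings exist by Kantorovich–Rubinstein duality. ∎

## 4. The regime $\lambda\to\infty$

Write $u\nleftrightarrow v$ if $u$ and $v$ lie in different components of $G_p$, and put $\theta(u,v)=\mathbb P(u\nleftrightarrow v\mid G)$. Sums over $(u,v)\in G$ run over oriented edges.

**Lemma 6.** For every $G\in\mathcal G(d)$,
$$\sum_{(u,v)\in G}d_ud_v\,\theta(u,v)\le 2\Delta m(1-p)/p .$$

*Proof.* Fix $U\subseteq V$. For an edge $uv$ of $G[U]$, let $a$ be the probability that $u$ and $v$ are disconnected in $G_p[U]-uv$. Then $\theta(u,v)\le(1-p)a$, and $uv$ is a bridge of $G_p[U]$ with probability $pa$. There are at most $|U|$ bridges, so $\theta$ sums to at most $|U|(1-p)/p$ over the edges of $G[U]$. Now average over a random set $U$ containing each $v$ independently with probability $d_v/\Delta$. ∎

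*Proof of Theorem 2(a).* We have $N\le\sum_v\min(1,pd_v)\le2N$. Eventually $pn\ge1$, so $N\ge\bar d/2\to\infty$.

Let $Y$ be the number of non-isolated vertices of $G_p$. Given $G$, its mean is $N$. Its variance is at most $2N$, because only adjacent vertices are correlated, with covariance $p(1-p)^{d_u+d_v-1}$. So it suffices to place all but $o_{\mathbb P}(N)$ non-isolated vertices in one component.

Let $d'_v$ be the degree of $v$ in $G_p$. Put
$$\mu_v=d_v/m\le1/\bar d,\qquad\beta_v=\sum_{a:\,va\in G}\mu_a\theta(v,a).$$
For deterministic weights $\alpha_u\in[0,1]$ with $R:=p\sum_u\alpha_ud_u\ge N$, define
$$X_\alpha=\sum_{u,a}\alpha_ud'_ud'_a\mathbf 1_{u\nleftrightarrow a}.$$
We claim that
$$\mathbb EX_\alpha\le O(nR)+p^2m\,\mathbb E\sum_{(u,v)\in G}\alpha_u(\beta_u+\beta_v). \tag{9}$$
The variable $X_\alpha$ counts, with weight $\alpha_u$, pairs of open oriented edges $(u,v),(a,b)$ in different components. There are three cases.

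- *$ab$ is a bridge of $G_p$.* These pairs contribute at most $2nR$ in expectation.
- *$ua$ or $vb$ is an edge of $G$.* By Harris's inequality, requiring $uv$ and $ab$ to be open does not increase the probability that two given vertices are disconnected. So these pairs contribute at most the last term of (9).
- *Neither holds.* Replace $uv,ab$ by open edges $ua,vb$. This preserves the probability of the pair $(G,G_p)$ and merges two components. In a graph on $k$ vertices, at most $8k^2$ switchings increase the number of components by one ([JPRR]; see [LMP, Lemma 2.1]). Apply this to the non-isolated vertices. Double counting bounds the contribution by $8\,\mathbb EY^2=O(nR)$.

First take $\alpha\equiv1$. Lemma 6 gives $\sum_v\mu_v\beta_v\le2/\lambda$, so $\mathbb EX_\alpha=O((pm)^2/\lambda)$. Also
$$\mathbb E\sum_v|d'_v-pd_v|\le\sqrt{npm}=o(pm).$$
It follows that some component of $G_p$ has $\mu$-mass $1-o_{\mathbb P}(1)$ and total open degree $(1-o_{\mathbb P}(1))pm$.

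The same holds with $p/2$ in place of $p$. Couple $G_p$ so that it contains two percolations with parameter $p/2$, independent given $G$. Let $\mathcal C$ be the component of largest $\mu$-mass in the first. If the neighbours of $v$ in $\mathcal C$ have mass $t$, there are at least $t\bar d$ of them. The second percolation then joins $v$ to $\mathcal C$ except with probability at most $e^{-t\lambda/2}$. Since $te^{-t\lambda/2}\le1/\lambda$,
$$\max_v\beta_v\le\mathbb E[1-\mu(\mathcal C)\mid G]+1/\lambda .$$
The right side has expectation $o(1)$.

Now take $\alpha_u=\min(1,1/(pd_u))$, so that $R\le2N$. Then (9) gives $\mathbb EX_\alpha=o(Npm)$. So the sum of $\alpha_ud'_u$ outside the dominant component of $G_p$ is $o_{\mathbb P}(N)$.

Fix $\eta\in(0,1/2)$. A non-isolated vertex has $\alpha_ud'_u\ge\eta$ unless $1\le d'_u<\eta pd_u$. That event requires $pd_u>1/\eta$, which holds for at most $2N$ vertices. For each of them it has probability at most $4\eta$, by Chebyshev's inequality. Letting $\eta\to0$ completes the proof. ∎

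## 5. Large components merge

Let $N_{\ge r}(\cdot)$ count the vertices in components of order at least $r$.

**Proposition 7.** Suppose $\lambda=\Theta(1)$ and one of the following holds:

- **(A)** $\bar d\to\infty$;
- **(B)** $\bar d=O(1)$, and $\Omega(n)$ degrees are at least 2;
- **(C)** $\bar d=O(1)$, only $o(n)$ degrees are at least 2, and $(1-p)\Delta=o(n)$.

Then for every $\varepsilon\in(0,1)$ and every sufficiently large fixed $r$, whp under the monotone coupling,
$$L_1\ge N_{\ge r}(G_{(1-\varepsilon)p})-\varepsilon n .$$

*Proof in case (C).* Let $U$ be the set of vertices of degree 1 with an open edge to a vertex of degree at least 2, where degrees refer to $G$. Then $N_{\ge3}(G_p)\le|U|+o(n)$. Consider pairs $u,u'\in U$ in different components, with neighbours $a,a'$.

By Lemma 6, the expected number of such pairs with $aa'\in G$ is $o(n^2)$. If $aa'\notin G$, switch $ua,u'a'$ to open edges $uu',aa'$. Then $aa'$ is an open bridge between vertices of degree at least 2. Bridges form a forest, so there are $o(n)$ such bridges, and hence $o(n^2)$ reverse switchings.

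So $o_{\mathbb P}(n^2)$ pairs in $U$ are separated. Therefore one component contains all but $o_{\mathbb P}(n)$ vertices of $U$. ∎

*Proof in cases (A) and (B).* Constants below may depend on $\varepsilon$ and on the sequence, but not on $r$.

Colour the edges of $B=G_{(1-\varepsilon)p}$ blue and the other edges of $G$ red. Let $A$ be the union of the blue components of order at least $r$. A *split* is a partition $A=A_1\cup A_2$ into unions of blue components with $|A_1|,|A_2|\ge\varepsilon n/3$. There are at most $2^{n/r}$ splits. If the conclusion fails, then grouping the components of $G_p$ greedily gives a split whose sides are not joined in $G_p$.

Call $v$ *ordinary* if $d_v\le D:=C_0\bar d$. Take the constant $C_0\ge9/\varepsilon$, so that at most $\varepsilon n/9$ vertices are not ordinary. In case (B), also take it large enough that $\Omega(n)$ ordinary vertices have degree at least 2. Note that $nD=O(m)$.

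**Step 1.** *There is $\gamma>0$ such that whp the following holds for every union $U\subseteq A$ of blue components with $|U|\ge\varepsilon n/3$. At least $\gamma m$ red oriented edges $(b,w)$ have $b\in U$ and $w$ ordinary.*

Fix $G$ and a set of at most $n/r$ roots. Explore their blue components by repeatedly revealing the colour of an unexamined edge $(b,w)$ with $b$ already reached. Record the colour whenever $w$ is ordinary. The record is an initial segment of an i.i.d. sequence. If $r\ge9/\varepsilon$ and at least $\varepsilon n/3$ vertices are reached, the record has at least $\varepsilon n/9$ blue entries.

In the i.i.d. sequence, the red runs preceding successive blue entries are independent. Each has length at least $1/p$ with probability
$$(1-p+\varepsilon p)^{\lceil1/p\rceil}\ge\varepsilon^{p\lceil1/p\rceil}\ge\varepsilon^2 .$$
By Chernoff's bound, the first $\varepsilon n/9$ runs contain $\Omega(n/p)=\Omega(m)$ red entries, except with probability $e^{-\Omega(n)}$. For large $r$, a union bound over the root sets proves the claim.

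**A switching principle.** Given $B$, the red graph is uniform among the simple graphs that are edge-disjoint from $B$ and have the remaining degrees. A *switching* replaces red edges $vz,wb$ by red edges $vb,wz$. It is allowed if $v\ne b$, $w\ne z$ and $vb,wz\notin G$.

For a set $\mathcal B$ of red graphs, let $\mathcal B_j$ consist of those within $j$ switchings of $\mathcal B$. Consider a class of switchings, possibly counted with multiplicity. Suppose that each graph in $\mathcal B_{\lfloor\delta m\rfloor}$ admits at least $2K>0$ of them and arises from at most $K$. Double counting gives $|\mathcal B_{j+1}|\ge2|\mathcal B_j|$ for $j<\lfloor\delta m\rfloor$. Hence
$$\mathbb P(\mathcal B\mid B)\le2^{-\lfloor\delta m\rfloor}. \tag{10}$$

A *cherry* is a triple $(a,v,z)$ with $a\ne z$, $av,vz\in G$ and $v$ ordinary. It is *usable* if $a\in A$, the edge $vz$ is red, and either $z\in A$ or $d_z\le\sqrt n$. There are at most $mD$ cherries, and a switching creates or destroys $O(D)$ of them.

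**Step 2.** *There is $\gamma'>0$ such that whp, if $|A|\ge\varepsilon n/3$, there are at least $\gamma'm\bar d$ usable cherries.*

In case (A), let $t_v$ count the red edges from an ordinary vertex $v$ to $A$. Step 1 and convexity give $\sum_vt_v(t_v-1)\ge\gamma m(\gamma\bar d-1)$, which suffices.

In case (B), $p=\Theta(1)$, so whp $A$ contains every vertex of degree above $\sqrt n$. By Chebyshev's inequality, whp the set $V_2$ of ordinary vertices with red degree at least 2 has size $\Omega(n)$. Both properties depend only on $B$. Fix such a $B$.

Let $X$ count the oriented edges $(v,a)\in G$ with $v\in V_2$ and $a\in A$. Each extends to a usable cherry. Let $\mathcal B$ be the event that $X<\delta m$ although the conclusion of Step 1 holds for $U=A$. For small $\delta$, every graph in $\mathcal B_{\lfloor\delta m\rfloor}$ has $X=O(\delta m)$. It also has $\Omega(m^2)$ pairs of red edges $(v,z),(b,w)$ with $v\in V_2$, $z\notin A$, $b\in A$ and $w$ ordinary.

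At most $XDn$ of these pairs have $vb\in G$. Since $d_z\le\sqrt n$, only $O(m\sqrt nD)=o(m^2)$ have $wz\in G$, $w=z$ or $v=b$. So $\Omega(m^2)$ pairs can be switched. A graph arises from at most $Xm=O(\delta m^2)$ such switchings, because the new edge $(v,b)$ is counted by $X$. For small $\delta$, (10) proves the claim.

**Step 3.** Given a split, call a cherry $(a,v,b)$ with $a\in A_1$ and $b\in A_2$ a *link*, and let $T$ be the number of links. *There is $\delta>0$ such that whp every split has $T\ge\delta m\bar d$.*

Fix $B$ and a split. Let $\mathcal B$ be the event that all of the following hold:

- $T<\delta m\bar d$;
- at least $\gamma'm\bar d/2$ usable cherries start in $A_1$;
- the conclusion of Step 1 holds for $A_2$.

For small $\delta$, every graph in $\mathcal B_{\lfloor\delta m\rfloor}$ has $T=O(\delta m\bar d)$. It also offers $\Omega(m^2\bar d)$ choices of a usable cherry $(a,v,z)$ with $a\in A_1$ and a red edge $(b,w)$ with $b\in A_2$ and $w$ ordinary. We discard the following choices.

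- Those with $z\in A_2$. There are at most $Tm$.
- Those with $vb\in G$. Here $(a,v,b)$ is a link, so there are at most $TDn$.
- Those with $z\in A_1$ and $wz\in G$. Here $(z,w,b)$ is a link, so there are at most $TnD$.
- Those with $d_z\le\sqrt n$ and $wz\in G$, and those with $v=b$ or $w=z$. There are $O(mD^2\sqrt n)=o(m^2\bar d)$.

For small $\delta$, $\Omega(m^2\bar d)$ choices remain. Each gives an allowed switching that makes $(a,v,b)$ a link. A graph therefore arises from at most $Tm=O(\delta m^2\bar d)$ such choices. So (10) applies. For large $r$, a union bound over the splits, together with Steps 1 and 2 and the symmetry between $A_1$ and $A_2$, proves the claim.

**Step 4.** Obtain $G_p$ from $B$ by letting each orientation of each edge of $G$ open that edge independently with probability $q$, where
$$(1-(1-\varepsilon)p)(1-q)^2=1-p .$$
Then $q\ge\varepsilon p/2=\Omega(1/\bar d)$.

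Suppose an ordinary vertex has $t_1$ neighbours in $A_1$ and $t_2$ in $A_2$. Its outgoing edges join the two sides with probability $\Omega(t_1t_2/\bar d^{\,2})$, independently of the other vertices. By Step 3, a given split stays unjoined with probability at most $e^{-\Omega(T/\bar d^2)}=e^{-\Omega(n)}$. For large $r$, a union bound over the splits finishes the proof. ∎

## 6. The formulas

We need two continuity lemmas. For a nonnegative symmetric matrix $\kappa$ and a vector $\gamma\ge0$, let $\rho(\kappa,\gamma)$ be the largest solution in $[0,1]^V$ of the coordinatewise equation $f=1-e^{-\kappa f-\gamma}$. By monotone iteration, it dominates every *subsolution*, meaning every $f$ with $f\le1-e^{-\kappa f-\gamma}$. The norm $\|\cdot\|_1$ is the sum of the absolute values of all entries.

**Lemma 8.** For all nonnegative symmetric matrices $\kappa,\kappa'$,
$$\|\rho(\kappa,\gamma)\|_1\le\|\rho(\kappa',0)\|_1+5n^{2/3}\bigl(\|\gamma\|_1+\|\kappa-\kappa'\|_1\bigr)^{1/3}.$$

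*Proof.* The vector $\rho(\kappa,\gamma)$ is a subsolution for $\kappa'$ once $\sum_u|\kappa_{uv}-\kappa'_{uv}|$ is added to each $\gamma_v$. So we may assume $\kappa'=\kappa$.

Let $a=\rho(\kappa,\gamma)$ and $b=\rho(\kappa,\gamma/2)$. By concavity, $a/2$ is a subsolution for $\gamma/2$, so $a/2\le b\le a$. By the symmetry of $\kappa$,
$$\sum_v\bigl(a_v\log(1-b_v)-b_v\log(1-a_v)\bigr)=\langle b,\kappa a+\gamma\rangle-\langle a,\kappa b+\gamma/2\rangle\le\|\gamma\|_1 .$$
Expanding the logarithms shows that each summand is at least $a_vb_v(a_v-b_v)/2\ge(a_v-b_v)^3$. Hölder's inequality gives $\|a-b\|_1\le n^{2/3}\|\gamma\|_1^{1/3}$.

Sum this bound over $\gamma,\gamma/2,\gamma/4,\dots$. The solutions decrease to a solution for $\gamma=0$, and the lemma follows. ∎

**Lemma 9.** Let $\phi_i$ and $\phi$ be power series with nonnegative coefficients summing to at most 1. Suppose $\phi_i\to\phi$ coefficientwise and $\phi(z)\not\equiv z$. Then the smallest fixed point of $\phi_i$ in $[0,1]$ converges to that of $\phi$.

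*Proof.* Let $\xi$ be the smallest fixed point of $\phi$. Then $\phi(z)>z$ on $[0,\xi)$. By convexity and $\phi(z)\not\equiv z$, we have $\phi(z)<z$ on $(\xi,1)$. The claim follows because $\phi_i\to\phi$ uniformly on compact subsets of $[0,1)$. ∎

*Proof of Theorem 2(b) and (c).* We may pass to subsequences. If $\lambda\to0$, everything is of order $o(n)$: the expected number of open edges is $pm/2=o(n)$, while $\sum_v\rho_v\le pm$ and $0\le n-g(\xi)\le|H|+pm$. So assume that $\lambda$ tends to a positive constant and that one case of Proposition 7 applies.

One edge changes $N_{\ge r}$ by at most $2r$. For $q\le p$, the function $G\mapsto\mathbb E[N_{\ge r}(G_q)\mid G]$ is therefore $2rp$-Lipschitz. By the Efron–Stein inequality, the conditional variance is $O(r^2pm)$. Theorem 1 now gives
$$N_{\ge r}(G_q)=E_r(q)+o_{\mathbb P}(n),$$
where $E_r(q)=\mathbb EN_{\ge r}(\Gamma_q)$ in (b) and $E_r(q)=\mathbb EN_{\ge r}(M_q)$ in (c).

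Let $\ell$ be the claimed value of $L_1$. We will show that, for both $q=p$ and $q=(1-\varepsilon)p$,
$$\lim_{\varepsilon\to0}\ \limsup_{r\to\infty}\ \limsup_{n\to\infty}\ \frac{|E_r(q)-\ell|}{n}=0. \tag{11}$$
The theorem then follows from Proposition 7 and the bound $L_1+L_2\le N_{\ge r}(G_p)+2r$.

**Proof of (11) in (b).** Here $p\to0$. Consider the branching process in which an individual of type $v$ has independent $\mathrm{Poisson}(qW_{uv})$ numbers of children of each type $u$. Let $T_v$ be its total size when started from $v$.

Explore the component of $v$ in $\Gamma_q$ one pair at a time, stopping at $r$ vertices. Couple each Bernoulli trial with its Poisson counterpart. A trial of mean $a\le p$ disagrees with probability at most $a^2\le pa$, and the expected sum of the means tried is at most $r$. A type already seen recurs with probability at most $r^2p$. Hence
$$E_r(q)=\sum_v\mathbb P(T_v\ge r)+o(n).$$

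The survival probabilities are $\rho(qW,0)$. For a constant $\gamma>0$, the vector $(1-\mathbb Ee^{-\gamma T_v})_v$ solves the equation defining $\rho(qW,\gamma\mathbf 1)$. Therefore
$$\rho_v(qW,0)\le\mathbb P(T_v\ge r)\le\rho_v(qW,\gamma\mathbf 1)+e^{-\gamma r}.$$
Take $\gamma=r^{-1/2}$. Since $\|pW-qW\|_1\le\varepsilon\lambda n$, Lemma 8 gives (11).

**Proof of (11) in (c).** Pass to a subsequence on which $p\to p_0>0$, $\sigma/n\to\sigma_0$, and
$$\frac1n\sum_{v\in L}\mathbb P(|S_v|=j,\ k_v=k)\to\pi_{jk}\qquad\text{for all }j,k.$$
Since $\bar d$ is bounded, $\pi$ is a probability distribution. Also $\sum k\pi_{jk}\le\sigma_0$. By Chebyshev's inequality, the empirical frequencies of the types $(|S_v|,k_v)$ converge in probability to $\pi$, and $s/n$ converges in probability to $\sigma_0$. By Chernoff's bound, whp every $h\in H$ has $\deg_Fh\ge m^{2/5}/2$.

Explore $M_q$ from a uniform vertex, revealing the pairing as needed. In the limit, the root has type $(j,k)$ with probability $\pi_{jk}$. If $\sigma_0=0$, it has no half-edges. Otherwise a half-edge leads to a new vertex of type $(j,k)$ with probability $k\pi_{jk}/\sigma_0$, and with the remaining probability to a vertex whose degree tends to infinity. Collisions in a bounded number of steps are negligible, since $k_v\le m^{2/5}=o(n)$.

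An open edge to $H$, or to a vertex of diverging degree, yields at least $r$ vertices with probability tending to 1. So when $q\to t$, the usual generating function recursion gives
$$\lim_{r\to\infty}\lim_{n\to\infty}\frac{E_r(q)}n=1-g_t(\xi_t),\qquad g_t(z)=\sum_{j,k}\pi_{jk}(1-t)^jz^k .$$
Here $\xi_t$ is the smallest fixed point of $\phi_t(z)=1-t+tg_t'(z)/\sigma_0$. If $\sigma_0=0$, then $g_t$ is constant and $\xi_t$ is irrelevant.

Uniformly on $[0,1]$, we have $g/n\to g_{p_0}$, and $g_t\to g_{p_0}$ as $t\to p_0$. By Lemma 9, (11) holds unless $\sigma_0>0$ and $\phi_{p_0}(z)\equiv z$.

In that case $p_0=1$ and $2\pi_{02}=\sigma_0$, so $\pi_{jk}=0$ for all other types with $k\ge1$. Take finite weights whose law approximates that of $F$ arbitrarily closely, and put $X=\sum_{h\in H}x_h$. Every vertex of degree 2 satisfies
$$\frac{\mathbb P(|S_v|=1)}{\mathbb P(|S_v|=0)}=\frac{2X}y .$$
Since $\pi_{11}=0<\pi_{02}$, we get $X=o(y)$. By (8), the expected number of edges of $F$ is at most $X^2+X\sigma/y+o(1)=o(n)$. Hence $\pi_{02}=1$ and $m=\sigma+o(n)=2n+o(n)$. This gives (E2), which was excluded. ∎

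## 7. Proof of Theorem 3

By Theorem 2, $L_1/n$ is concentrated around a deterministic value. So if there is no giant, then some subsequence has none along any further subsequence. The same is true for failure of the stated criteria. It therefore suffices to show that every subsequence has a further subsequence along which the equivalence holds. We assume that $\lambda$, $p$, $\bar d$ and $p\|W\|$ converge in $[0,\infty]$.

If $\lambda\to0$, there is no giant and both criteria fail. If $\lambda\to\infty$, the second inequality of (2) holds for $C\ge3$. Also $p\|W\|\ge\lambda$ and $N\ge\bar d/2$. So both parts follow from Theorem 2(a). From now on assume $\lambda=\Theta(1)$.

**Part (b).** If $\lim p\|W\|\le1$, then for each fixed $\varepsilon>0$ we eventually have $\rho((1-\varepsilon)pW,0)=0$. Lemma 8 gives $\sum_v\rho_v=o(n)$.

If $\lim p\|W\|>1$, take a nonnegative top eigenvector $\psi$ of $W$ with $\max_v\psi_v=1$. The entries of $W$ are at most 1, so $\sum_v\psi_v\ge\|W\|\ge\bar d=\Omega(n)$. For a small constant $c>0$, the vector $c\psi$ is a subsolution. Hence $\sum_v\rho_v=\Omega(n)$.

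**Part (a).** Choose $v$ with probability $d_v/m$. We may assume that the law of $d_v/\bar d$ converges on $[0,\infty]$. Let $\tau$ be the limiting mass at $\infty$. If $\omega\to\infty$ slowly enough, then $U=\{v:d_v>\omega\bar d\}$ satisfies
$$d(U)=(\tau+o(1))m,\qquad|U|\le n/\omega,\qquad\omega^2\bar d=o(n).$$

*Case $\tau=1$.* Here $N\le|U|+p\,d(U^c)=o(n)$. So there is no giant, and (2) fails.

*Case $0<\tau<1$.* The second inequality of (2) holds for large $C$. We show that there is a giant, which also forces $N=\Omega(n)$.

Let $Y$ count the edges between $U$ and $U^c$. Switch an oriented edge inside $U$ with one inside $U^c$, creating two crossing edges. There are $(d(U)-Y)(d(U^c)-Y)$ pairs, of which at most $2Y|U|\omega\bar d\le2Ym$ are blocked. There are at most $Y^2$ reverse switchings. Double counting gives
$$\mathbb EY\ge\frac{d(U)\,d(U^c)}{3m}=\Omega(m).$$

For a large constant $C_1$, the vertices with degrees in $(C_1\bar d,\omega\bar d]$ have total degree at most half of this bound. So in expectation, $\Omega(m)$ edges join $U$ to vertices of degree at most $C_1\bar d$. Such a vertex with $j$ neighbours in $U$ has an open edge to $U$ with probability $\Omega(j/\bar d)$. Given this, its component has order at least $r$ with probability $1-o(1)$, for each fixed $r$.

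Thus $\liminf\mathbb EN_{\ge r}(G_p)/n\ge c$ for some $c>0$ independent of $r$. By (11), there is a giant.

*Case $\tau=0$.* Now $N=\Omega(n)$, and $p(d_v-1)$ converges in law to a finite random variable $X$. So (2) holds for some $C$ exactly when $\mathbb EX>1$.

Suppose first that $\bar d=O(1)$. Then $d(H)=o(n)$ and the degrees are uniformly integrable. In the notation of Section 6, $g_{p_0}(1)=\phi_{p_0}(1)=1$ and $\phi'_{p_0}(1)=\mathbb EX$. Also $\phi_{p_0}$ is not the identity. So $g_{p_0}(\xi_{p_0})<1$ exactly when $\mathbb EX>1$.

Suppose instead that $\bar d\to\infty$. The form of $W$ found in Section 3.1 gives, for distinct $a,b,u,v$,
$$W_{ab}W_{uv}(1-W_{av})(1-W_{ub})=W_{av}W_{ub}(1-W_{ab})(1-W_{uv}).$$
Hence
$$|W_{ab}W_{uv}-W_{av}W_{ub}|\le W_{ab}W_{uv}(W_{av}+W_{ub})+W_{av}W_{ub}(W_{ab}+W_{uv}).$$
Summed over distinct vertices outside $U$, the right side is $O(m(\omega\bar d)^2)=o(m^2)$. Quadruples that meet $U$ or repeat a vertex contribute $O(m\,d(U)+m\omega\bar d)=o(m^2)$ to the sum of the left side. Summing over $u,v$ inside the absolute value therefore gives
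$$\sum_{a,b}\Bigl|W_{ab}-\frac{d_ad_b}m\Bigr|=o(m).$$

By Lemma 8, $\sum_v\rho_v=\sum_v(1-e^{-pd_v\eta})+o(n)$, where $\eta$ is the largest root of
$$\eta=\sum_v\frac{d_v}m\bigl(1-e^{-pd_v\eta}\bigr).$$
The sum $\sum_v(1-e^{-pd_v\eta})$ is $\Theta(\eta n)$. Apply Lemma 9 with $z=1-\eta$ and $\phi(z)=\mathbb Ee^{-X(1-z)}$. It shows that $\eta$ converges, and that its limit is positive exactly when $\mathbb EX>1$. ∎
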